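\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\RE}{\mathsf{RE}}
\newcommand{\MIP}{\mathsf{MIP}^*}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KG}{\operatorname{KG}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bj}{\mathbf j}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}

\title{Vector colourings and a short proof of undecidability\\ for quantum graph homomorphism}
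\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a short proof that the quantum homomorphism problem is $\RE$-complete for Kneser graphs, $q$-Kneser graphs, and the complements of Johnson, Grassmann, and Hamming graphs, a theorem of Ciardo, Hebbeker, Joubert, Krei{\ss}, and Mottet. The proof uses only that these graphs are non-bipartite, so it yields the full quantum Hell--Ne\v{s}et\v{r}il dichotomy, in both the oracular and non-oracular models. An optimal vector colouring turns a quantum polymorphism into a family of orthogonal subspaces, and a dimension count then gives a direct reduction from $\MIP=\RE$.
\end{abstract}

\tableofcontents

\section{Introduction}

In the homomorphism game for graphs $F$ and $G$, two separated players each receive a vertex of $F$ and answer with a vertex of $G$. Equal questions must get equal answers, and adjacent questions must get adjacent answers. Classical players can win with certainty exactly when $F\to G$. Entangled players sometimes win in other cases too, and their perfect finite-dimensional strategies are called \emph{quantum homomorphisms}~\cite{MR}. In the \emph{oracular} model, the measurements at adjacent vertices are also required to commute~\cite{ABSZ}.

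For a fixed loopless target $G$, Hell and Ne\v{s}et\v{r}il proved that the classical problem is $\mathsf{NP}$-complete unless $G$ is bipartite~\cite{HN}. Bipartite targets remain easy in the quantum setting~\cite{MR}, while hardness has been established one family at a time. For $K_3$, undecidability is due to Harris~\cite{Harris}, building on~\cite{Ji,Slofstra}, and $\RE$-completeness to Culf and Mastel~\cite{CM}. Larger cliques were treated in the oracular model in~\cite{CDVZ}, and recently in the non-oracular model by Culf~\cite{Culf} and by Kidmose-Frederiksen and Nielsen~\cite{KN}, who also report an independent proof by Man\v{c}inska. Ciardo, Joubert, and Mottet introduced quantum polymorphisms and used them to settle odd cycles~\cite{CJM}.

The work closest to ours is that of Ciardo, Hebbeker, Joubert, Krei{\ss}, and Mottet~\cite{CHJKM}, who proved oracular $\RE$-completeness for five families derived from association schemes. They show that all projectors in a quantum polymorphism of such a graph commute. For each family, this requires a set representation, a matching spectral certificate, and the computation of a space called the edge kernel. Hardness then follows from the theory of commutativity gadgets in~\cite{CJM} and the algebraic form of the classical Hell--Ne\v{s}et\v{r}il theorem.

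We show that these steps can be dropped, and that doing so removes every hypothesis on the target except the necessary one.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
For every finite loopless non-bipartite graph $G$, the problem of deciding whether an input graph has a quantum homomorphism to $G$ is $\RE$-complete, in both the oracular and non-oracular models.
\end{restatable}

Completeness refers to computable many-one reductions. The theorem answers the classification question in~\cite[\S2.6]{CHJKM} and proves~\cite[Conjecture~4.1]{KN}. It contains the main theorem of~\cite{CHJKM}, which is the oracular case of the following statement.

\begin{restatable}{corollary}{corfamilies}\label{cor:families}
In both models, the quantum homomorphism problem is $\RE$-complete for each of these targets:
\begin{itemize}
\item $\KG(n,k)$ and $\KG_q(n,k)$, for $n>2k\geq2$ and $q$ a prime power;
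\item $\overline{J(n,k)}$ and $\overline{J_q(n,k)}$, for $n>2k\geq4$ and $q$ a prime power;
\item $\overline{H(d,q)}$, for $d\geq2$ and $q\geq3$.
\end{itemize}
\end{restatable}

We keep one idea from~\cite{CHJKM}: equality in a spectral bound forces an operator-valued function on a graph power to be a sum of one-variable functions. There, the bound concerns independent sets, and its tightness must be verified for the graph at hand. We use vector colourings instead, for which semidefinite duality supplies a tight bound for \emph{every} graph. We also make no attempt to prove commutation. Orthogonality of the one-variable summands is enough to decode a strategy for a nonlocal game. Apart from textbook facts, the only result we import is $\MIP=\RE$~\cite{JNVWY}, on which~\cite{CHJKM} also rests.

\section{Overview of results and techniques}

Graphs are finite, undirected, and loopless unless stated otherwise, and Hilbert spaces are nonzero and finite-dimensional. A \emph{PVM} is a finite family of projectors summing to $I$; its members are then mutually orthogonal. We fix a non-bipartite graph $G=(X,E)$ and put $v=|X|$.

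\begin{definition}[\cite{MR,ABSZ}]
A \emph{quantum homomorphism} from $F$ to $G$ over a Hilbert space $H$ assigns a PVM $(Q_{x,a})_{a\in X}$ on $H$ to each vertex $x$ of $F$, so that
\[
Q_{x,a}Q_{y,b}=0\qquad\text{whenever }x\sim_Fy\text{ and }a\not\sim_Gb.
\]
It is \emph{oracular} if, in addition, $Q_{x,a}$ and $Q_{y,b}$ commute for all $a,b\in X$ whenever $x\sim_Fy$.
\end{definition}

Thus quantum homomorphisms are not assumed oracular unless we say so.

\subsection{Vector colourings}

A vector colouring~\cite{KMS} places the vertices on a unit sphere with adjacent vertices far apart. The next lemma provides an optimal one, together with a distribution on edges that certifies its optimality. It is a form of the known spectral description of the vector chromatic number $1+1/\rho$; see~\cite{Galtman,GRRSVprod}. We include a proof.

\begin{restatable}{lemma}{lemcertificate}\label{lem:certificate}
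There exist $\rho\in(0,1)$, unit vectors $g_a\in\R^v$ for $a\in X$, a connected non-bipartite subgraph $Z$ of $G$, and a symmetric probability distribution $\nu$ whose support is the set of ordered edges of $Z$, such that
\begin{enumerate}
\item[(i)] $\langle g_a,g_b\rangle\leq-\rho$ whenever $a\sim_Gb$;
\item[(ii)] $\E\,h(z)h(z')\geq-\rho\,\E\,h(z)^2$ for every real function $h$ on the vertices of $Z$, where $(z,z')$ has law $\nu$.
\end{enumerate}
\end{restatable}

These objects are fixed from now on.

\subsection{Orthogonal subspaces from quantum polymorphisms}

For a finite nonempty set $L$, the vertices of the power $Z^L$ are the tuples $\bx=(x_i)_{i\in L}$ of vertices of $Z$, with $\bx\sim\by$ if $x_i\sim_Zy_i$ for all $i$. A map $\sigma\colon L\to L'$ induces a homomorphism $\bx\mapsto\bx\circ\sigma$ from $Z^{L'}$ to $Z^L$. A quantum homomorphism $Q$ from $Z^L$ to $G$, which we call a \emph{quantum polymorphism}, therefore has a \emph{minor} $Q/\sigma$ from $Z^{L'}$ to $G$, given by $(Q/\sigma)_{\bx,a}=Q_{\bx\circ\sigma,a}$.

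Given $Q$ over $H$, define the linear maps
\[
S(\bx)=\sum_{a\in X}g_a\otimes Q_{\bx,a}\;\colon\;H\to\C^v\otimes H.
\]
For $i\in L$, let $V_i(Q)\subseteq\C^v\otimes H$ be the span of the ranges of all differences $S(\bx)-S(\bx')$ in which $\bx$ and $\bx'$ agree outside coordinate $i$.

\begin{restatable}{proposition}{proprigidity}\label{prop:rigidity}
Let $Q$ be a quantum homomorphism from $Z^L$ to $G$ over a space of dimension $d$.
\begin{enumerate}
\item[(a)] The spaces $V_i(Q)$, $i\in L$, are mutually orthogonal, and $d\leq\sum_i\dim V_i(Q)\leq vd$.
\item[(b)] For all $\sigma\colon L\to L'$ and $j\in L'$, we have $V_j(Q/\sigma)\subseteq\bigoplus_{i\in\sigma^{-1}(j)}V_i(Q)$.
\end{enumerate}
\end{restatable}

Composing a homomorphism with an optimal vector colouring is the method of Godsil, Roberson, Rooney, \v{S}\'amal, and Varvitsiotis~\cite{GRRSVhom}, who also analysed optimal vector colourings of products~\cite{GRRSVprod}. Maps such as $S$ underlie the monotonicity of theta-type parameters under quantum homomorphisms~\cite{MR,Roberson}. The eigenvalue calculation on powers that we use is standard~\cite{ADFS}. It appears in~\cite[\S5]{CHJKM}, and our argument with even walks has a counterpart in~\cite[\S4.1]{CHJKM}.

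\subsection{From subspaces to strategies}

A \emph{game} consists of finite sets $\cU$ of questions and $\cA$ of answers, a distribution with support $\cC\subseteq\cU\times\cU$, and a set $R_c\subseteq\cA\times\cA$ of accepted answer pairs for each $c\in\cC$. In a \emph{quantum strategy}, the two players share a state in a finite-dimensional space $H_A\otimes H_B$, and each answers by measuring their own factor.

\begin{theorem}[$\MIP=\RE$~\cite{JNVWY}; see also~{\cite[\S3]{MS}}]\label{thm:mip}
From a Turing machine $\cM$ one can compute a game with the following properties.
\begin{enumerate}
\item[(a)] If $\cM$ halts, there are PVMs $(N_{u,\alpha})_{\alpha\in\cA}$, $u\in\cU$, on a common Hilbert space such that, for every $c=(u,u')\in\cC$, the projectors $N_{u,\alpha}$ and $N_{u',\beta}$ commute for all $\alpha,\beta$, and their product is zero when $(\alpha,\beta)\notin R_c$.
\item[(b)] If $\cM$ does not halt, no quantum strategy wins with probability greater than $1/2$.
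\end{enumerate}
\end{theorem}

Part (a) is the operator form of a perfect oracularisable synchronous strategy, restricted to a subspace on which its trace is faithful.

We attach a power of $Z$ to each question and glue these powers along minors, as is usual for promise CSPs~\cite{BBKO} and their quantum versions~\cite{CJM,Culf}. \Cref{prop:rigidity} then gives each question a PVM on some subspace of $\C^v\otimes H$. The remaining obstacle is that this subspace depends on the question. To remove it, we use short \emph{sequences} of questions, in the spirit of~\cite{FK,BK}. Extending a sequence can only enlarge its subspace, and the dimension stays between $d$ and $vd$. Hence some sequence has a subspace that no further question enlarges by much, and the players can use that subspace for all questions.

\subsection{Outlook}

Beyond $\RE$-completeness, the authors of~\cite{CHJKM} obtain commutativity gadgets for their five families. We do not reprove that additional fact. It cannot hold in the generality of \Cref{thm:main}, since the diamond graph has no such gadget~\cite{CDVZ}. Of the two classification problems in~\cite[\S2.6]{CHJKM}, the one asking which graphs admit commutativity gadgets is thus left open here.

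\section{Preliminaries on linear algebra}

We write $\|A\|^2=\Tr(A^*A)$ for the squared Frobenius norm. If $A,B\succeq0$, then $\Tr(AB)\geq0$, with equality only when $AB=0$. If $(P_\alpha)$ and $(P'_\beta)$ are two families, each consisting of mutually orthogonal projectors, then
\begin{equation}\label{eq:blocks}
\sum_{\alpha,\beta}\|P_\alpha AP'_\beta\|^2\leq\|A\|^2.
\end{equation}

A \emph{POVM} is a finite family of positive semidefinite operators summing to $I$. Let $(A_\alpha)$ and $(B_\beta)$ be POVMs on $\C^r$. Players who share the state $r^{-1/2}\sum_ie_i\otimes e_i$ and measure $(A_\alpha)$ and $(B_\beta^\top)$, respectively, obtain $(\alpha,\beta)$ with probability $\Tr(A_\alpha B_\beta)/r$. By Naimark dilation, allowing POVMs in place of PVMs does not change the winning probabilities of quantum strategies.

\section{Rigidity of quantum polymorphisms}

\subsection{The dual certificate and its powers}

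\lemcertificate*

\begin{proof}
Let $\rho$ be the largest number for which unit vectors in $\R^v$ satisfying (i) exist; the maximum is attained by compactness. A regular simplex shows that $\rho>0$. Also $\rho<1$, since $g_a=-g_b$ cannot hold on every edge of an odd cycle.

The Gram matrix $\Gamma$ of these vectors is optimal for the semidefinite program
\[
\text{maximise }\rho\quad\text{subject to}\quad\Gamma\succeq0,\qquad\Gamma_{aa}=1\ \ (a\in X),\qquad\Gamma_{ab}\leq-\rho\ \ (a\sim_Gb).
\]
The point $(\Gamma,\rho)=(I,-1)$ is strictly feasible, so the dual program attains the same value~\cite{VB}. That is, there are a symmetric entrywise nonnegative matrix $W$ supported on the edges of $G$ and a diagonal matrix $D$ with
\[
\sum_{a,b}W_{ab}=1,\qquad W+D\succeq0,\qquad\Tr D=\rho.
\]
Now $0\leq\Tr((W+D)\Gamma)=\sum_{a,b}W_{ab}\Gamma_{ab}+\rho\leq0$. Hence $(W+D)\Gamma=0$, and $\Gamma_{ab}=-\rho$ whenever $W_{ab}>0$. The diagonal entries of $(W+D)\Gamma=0$ then give $D_{aa}=\rho\sum_bW_{ab}$.

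Let $Z$ be a connected component of the graph formed by the edges with $W_{ab}>0$, and let $\nu$ be the normalised restriction of $W$ to $Z$. Condition (ii) says precisely that the principal submatrix of $W+D$ indexed by $Z$ is positive semidefinite. If $Z$ were bipartite, a proper colouring $h$ with values $\pm1$ would violate (ii), because $\rho<1$.
\end{proof}

Below, $(\bx,\by)$ is a random edge of $Z^L$ whose coordinates $(x_i,y_i)$ are independent with law $\nu$. Means of functions on the vertices of $Z$ refer to the marginal of $\nu$.

\begin{lemma}\label{lem:power}
Every complex function $h$ on the vertices of $Z^L$ satisfies
\[
\E\,\overline{h(\bx)}h(\by)\geq-\rho\,\E\,|h(\bx)|^2.
\]
If equality holds, then $h(\bx)=\sum_{i\in L}h_i(x_i)$ for some functions $h_i$ of mean zero.
\end{lemma}

\begin{proof}
The random walk on $Z$ defined by $\nu$ is reversible, so it has a real orthonormal eigenbasis $\phi_0=1,\phi_1,\phi_2,\dots$ with eigenvalues $\lambda_0=1,\lambda_1,\lambda_2,\dots$. For $j\neq0$ we have $\lambda_j<1$ by connectivity and $\lambda_j\geq-\rho>-1$ by \Cref{lem:certificate}(ii). Expand $h$ in the orthonormal basis of products $\prod_i\phi_{j_i}(x_i)$, with coefficients $\hat h(\bj)$. Then
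\[
\E\,\overline{h(\bx)}h(\by)=\sum_{\bj}|\hat h(\bj)|^2\prod_{i\in L}\lambda_{j_i},\qquad\E\,|h(\bx)|^2=\sum_{\bj}|\hat h(\bj)|^2.
\]
A negative product of eigenvalues has a factor in $[-\rho,0)$, and its other factors have modulus at most $1$, with equality only for $\lambda_0$. So every product is at least $-\rho$, and it can equal $-\rho$ only if exactly one $j_i$ is nonzero. Both claims follow.
\end{proof}

\subsection{Orthogonality of the coordinates}

\proprigidity*

\begin{proof}
By the definition of $S$,
\begin{equation}\label{eq:gram}
S(\bx)^*S(\by)=\sum_{a,b\in X}\langle g_a,g_b\rangle\,Q_{\bx,a}Q_{\by,b}.
\end{equation}
Taking $\by=\bx$ shows that $S(\bx)$ is an isometry, so $\|S(\bx)\|^2=d$. If $\bx\sim\by$, the numbers $\Tr(Q_{\bx,a}Q_{\by,b})$ are nonnegative, sum to $d$, and vanish unless $a\sim_Gb$. Thus \Cref{lem:certificate}(i) gives $\Tr(S(\bx)^*S(\by))\leq-\rho d$ on every edge. On the other hand, summing \Cref{lem:power} over the matrix entries of $S$ gives
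\[
\E\,\Tr(S(\bx)^*S(\by))\geq-\rho\,\E\,\|S(\bx)\|^2=-\rho d.
\]
Every edge of $Z^L$ has positive probability, so all these inequalities are equalities. Equality in \Cref{lem:power} gives maps $f_i(z)\colon H\to\C^v\otimes H$, with each $f_i$ of mean zero, such that
\begin{equation}\label{eq:sum}
S(\bx)=\sum_{i\in L}f_i(x_i).
\end{equation}
Equality on an edge $\bx\sim\by$ forces $Q_{\bx,a}Q_{\by,b}=0$ unless $\langle g_a,g_b\rangle=-\rho$. By~\eqref{eq:gram},
\begin{equation}\label{eq:edge}
S(\bx)^*S(\by)=-\rho I\qquad\text{whenever }\bx\sim\by.
\end{equation}

By~\eqref{eq:sum}, $V_i(Q)$ is spanned by the ranges of the differences $f_i(z_1)-f_i(z_2)$. Since $f_i$ has mean zero, $V_i(Q)$ contains the range of each $f_i(z)$. Hence $\sum_iV_i(Q)$ contains the range of the isometry $S(\bx)$, and its dimension lies between $d$ and $vd$.

To prove orthogonality, fix $i\neq j$. Suppose that $z_1,z_2$ have a common neighbour $z$ in $Z$, and that $z_1',z_2'$ have a common neighbour $z'$. Fix also an edge $pp'$ of $Z$. Listing coordinates $i$ and $j$ first, put
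\[
\bx^s=(z_s,z',p,\dots,p),\qquad\by^s=(z,z'_s,p',\dots,p')\qquad(s=1,2).
\]
Both $\bx^1$ and $\bx^2$ are adjacent to both $\by^1$ and $\by^2$, so~\eqref{eq:sum} and~\eqref{eq:edge} give
\[
\bigl(f_i(z_1)-f_i(z_2)\bigr)^*\bigl(f_j(z'_1)-f_j(z'_2)\bigr)=\bigl(S(\bx^1)-S(\bx^2)\bigr)^*\bigl(S(\by^1)-S(\by^2)\bigr)=0.
\]
As $Z$ is connected and non-bipartite, any two of its vertices are joined by a walk of even length. Telescoping along such walks shows that the left-hand side vanishes for arbitrary $z_1,z_2,z'_1,z'_2$. Thus $V_i(Q)\perp V_j(Q)$, which proves (a).

For (b), let $\bx,\bx'$ be vertices of $Z^{L'}$ that agree outside $j$. Then
\[
S(\bx\circ\sigma)-S(\bx'\circ\sigma)=\sum_{i\in\sigma^{-1}(j)}\bigl(f_i(x_j)-f_i(x'_j)\bigr),
\]
and the range of this map lies in $\bigoplus_{i\in\sigma^{-1}(j)}V_i(Q)$.
\end{proof}

\section{The reduction}

\subsection{Gluing powers of \texorpdfstring{$Z$}{Z}}

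Fix a game in which every $R_c$ is nonempty, and put $t=3v$. We use two kinds of \emph{words}, each with a set of \emph{labels}:
\begin{itemize}
\item a word $w\in\cU^s$ with $0\leq s\leq t$ has labels $L_w=\cA^s$, a singleton when $s=0$;
\item a word $wc$ with $w\in\cU^s$, $s<t$, and $c\in\cC$ has labels $L_{wc}=L_w\times R_c$.
\end{itemize}
For $w\in\cU^s$ with $s<t$, the following maps are called \emph{links}:
\begin{align*}
L_{wu}&\to L_w,&(\ell,\alpha)&\mapsto\ell&&(u\in\cU),\\
L_{wc}&\to L_{wu},&(\ell,\alpha,\beta)&\mapsto(\ell,\alpha)&&(c=(u,u')\in\cC),\\
L_{wc}&\to L_{wu'},&(\ell,\alpha,\beta)&\mapsto(\ell,\beta)&&(c=(u,u')\in\cC).
\end{align*}
Take a disjoint copy of $Z^{L_\omega}$ for each word $\omega$. For every link $\sigma\colon L_\omega\to L_{\omega'}$, identify each vertex $\bx$ in the copy for $\omega'$ with the vertex $\bx\circ\sigma$ in the copy for $\omega$. Call the resulting graph $F$; for the moment we allow it to have loops.

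Every edge of $F$ comes from one of the copies. Hence a quantum homomorphism from $F$ to $G$ is the same as a family of quantum homomorphisms $Q^\omega$ from $Z^{L_\omega}$ to $G$, over one Hilbert space, such that
\begin{equation}\label{eq:link}
Q^{\omega'}=Q^\omega/\sigma\qquad\text{for every link }\sigma\colon L_\omega\to L_{\omega'}.
\end{equation}
It is oracular if every $Q^\omega$ is.

\begin{lemma}\label{lem:complete}
If the game has PVMs as in \Cref{thm:mip}(a), then $F$ has an oracular quantum homomorphism to $G$.
\end{lemma}

\begin{proof}
For $c=(u,u')\in\cC$, the products $N_{c,(\alpha,\beta)}=N_{u,\alpha}N_{u',\beta}$ with $(\alpha,\beta)\in R_c$ form a PVM whose two marginals are the PVMs of $u$ and $u'$. For a word $\omega=\omega_1\cdots\omega_s$, define a PVM on the $t$-th tensor power of the given space by
\[
P^\omega_\ell=N_{\omega_1,\ell_1}\otimes\cdots\otimes N_{\omega_s,\ell_s}\otimes I^{\otimes(t-s)}\qquad(\ell\in L_\omega).
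\]
Every link $\sigma\colon L_\omega\to L_{\omega'}$ satisfies $P^{\omega'}_j=\sum_{\ell\in\sigma^{-1}(j)}P^\omega_\ell$. Therefore the PVMs
\[
Q^\omega_{\bx,a}=\sum_{\ell\,:\,x_\ell=a}P^\omega_\ell\qquad(a\in X)
\]
satisfy~\eqref{eq:link}. For fixed $\omega$ they all commute. The product $Q^\omega_{\bx,a}Q^\omega_{\by,b}$ is the sum of the $P^\omega_\ell$ with $(x_\ell,y_\ell)=(a,b)$. If $\bx\sim\by$ and $a\not\sim_Gb$, this sum is empty, because $Z$ is a subgraph of $G$.
\end{proof}

\subsection{Decoding a strategy}

\begin{lemma}\label{lem:sound}
If $F$ has a quantum homomorphism to $G$, then some quantum strategy wins the game with probability at least $2/3$.
\end{lemma}

\begin{proof}
Let $(Q^\omega)$ satisfy~\eqref{eq:link} over a space of dimension $d$. Write $V^\omega_\ell=V_\ell(Q^\omega)$ and $V^\omega=\bigoplus_\ell V^\omega_\ell$. By \Cref{prop:rigidity}, we have $d\leq\dim V^\omega\leq vd$ and $V^w\subseteq V^{wu}$. There is a word $w\in\cU^s$ with $s<t$ such that
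\begin{equation}\label{eq:stable}
\dim V^{wu}\leq\dim V^w+d/3\qquad\text{for all }u\in\cU.
\end{equation}
Otherwise, we could extend the empty word $t=3v$ times, gaining more than $d/3$ dimensions each time, and exceed $vd$.

Fix this $w$ and put $r=\dim V^w\geq d$. Let $T$, $T_u$, and $\Pi_{u,\alpha}$ be the projectors onto
\[
V^w,\qquad V^{wu},\qquad\text{and}\qquad\bigoplus_{\ell\in L_w}V^{wu}_{(\ell,\alpha)},
\]
respectively. For fixed $u$, the $\Pi_{u,\alpha}$ are mutually orthogonal and sum to $T_u$. By~\eqref{eq:stable}, $T_u-T$ is a projector of rank at most $d/3$.

The operators $T\Pi_{u,\alpha}T$, $\alpha\in\cA$, sum to $T$ and so form a POVM on $V^w$. Let the players use these POVMs, transposed for the second player, on a maximally entangled state. On questions $c=(u,u')\in\cC$, they answer $(\alpha,\beta)$ with probability
\[
\frac1r\Tr(T\Pi_{u,\alpha}T\Pi_{u',\beta})=\frac1r\|\Pi_{u,\alpha}T\Pi_{u',\beta}\|^2.
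\]

Suppose that $(\alpha,\beta)\notin R_c$. Apply \Cref{prop:rigidity}(b) to the two links out of $L_{wc}$. The range of $\Pi_{u,\alpha}$ lies in the sum of the spaces $V^{wc}_{(\ell,\alpha,\beta')}$ with $(\alpha,\beta')\in R_c$. The range of $\Pi_{u',\beta}$ lies in the sum of the spaces $V^{wc}_{(\ell,\alpha',\beta)}$ with $(\alpha',\beta)\in R_c$. No label occurs in both sums, so $\Pi_{u,\alpha}\Pi_{u',\beta}=0$ by \Cref{prop:rigidity}(a). Since $\Pi_{u,\alpha}T_u=\Pi_{u,\alpha}$, it follows that
\[
\Pi_{u,\alpha}T\Pi_{u',\beta}=-\Pi_{u,\alpha}(T_u-T)\Pi_{u',\beta}.
\]
Summing over the rejected pairs and using~\eqref{eq:blocks}, the probability of losing on $c$ is at most
\[
\frac1r\|T_u-T\|^2\leq\frac{d}{3r}\leq\frac13.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\thmmain*

\begin{proof}
In either model, the existence of a quantum homomorphism in a given dimension is a first-order statement over the reals, and hence decidable by Tarski's theorem. Trying all dimensions places both problems in $\RE$.

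For hardness, take a Turing machine $\cM$ and compute the game of \Cref{thm:mip}. If every $R_c$ is nonempty, construct $F$; this is effective because $Z$ and $t$ depend only on $G$. If $F$ is loopless, output it. When $\cM$ halts, $F$ has an oracular quantum homomorphism to $G$ by \Cref{lem:complete}. When $\cM$ does not halt, $F$ has no quantum homomorphism to $G$ at all, by \Cref{lem:sound} and \Cref{thm:mip}(b).

It remains to treat the cases where some $R_c$ is empty or $F$ has a loop. In both, $\cM$ does not halt. Indeed, an empty $R_c$ is incompatible with \Cref{thm:mip}(a). A loop at $x$ would force $Q_{x,a}=Q_{x,a}^2=0$ for all $a$, which is incompatible with \Cref{lem:complete}. In these cases we output $K_{v+1}$. It has no quantum homomorphism to $G$: for each $a$, the projectors $Q_{x,a}$ would be mutually orthogonal, giving $(v+1)I=\sum_a\sum_xQ_{x,a}\preceq vI$.

This reduces the halting problem to both problems at once.
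\end{proof}

\section{The Johnson, Grassmann, and Hamming families}

The graphs $\KG(n,k)$ and $\overline{J(n,k)}$ have the $k$-subsets of $\{1,\dots,n\}$ as vertices. Two subsets are adjacent when their intersection has size $0$ and at most $k-2$, respectively. The graphs $\KG_q(n,k)$ and $\overline{J_q(n,k)}$ are defined likewise on the $k$-dimensional subspaces of $\mathbb F_q^n$, with dimension in place of size. In $\overline{H(d,q)}$, two elements of $\{1,\dots,q\}^d$ are adjacent when they differ in at least two coordinates.

\corfamilies*

\begin{proof}
All these graphs are loopless, so by \Cref{thm:main} it suffices to find an odd closed walk in each. The sets $\{jk+1,\dots,jk+k\}$, taken modulo $2k+1$ for $j=0,\dots,2k$, form a closed walk of length $2k+1$ in $\KG(2k+1,k)\subseteq\KG(n,k)$. Replacing each set by the span of the corresponding standard basis vectors gives such a walk in $\KG_q(n,k)$. For $k\geq2$, these two walks also lie in $\overline{J(n,k)}$ and $\overline{J_q(n,k)}$, respectively. Finally, three distinct constant tuples form a triangle in $\overline{H(d,q)}$.
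\end{proof}

\end{document}
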